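# The Einstein Relation for Langevin Dynamics in a Random Potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a particle with inertia in a stationary random potential on $\mathbb R^d$, $d\ge1$, subject to friction, thermal noise and a constant force $f$. The potential has finite range of dependence and may be unbounded. Smooth Poisson and Gaussian potentials are included. We prove that for every $f\ne0$ the particle has a deterministic, nonzero limiting velocity $\bar v(f)$, and that $\bar v(f)=Df+o(|f|)$, where $D$ is the diffusivity of the unforced particle. The proof bounds the time spent at rare "red" places, as Slonim does for a random walk. Here the red places are those near which the potential is unusually large or has atypical spatial averages. We conclude with open questions.

*MSC 2020:* 60K37, 60H10, 82C31.
*Keywords:* Langevin equation, random potential, Einstein relation, asymptotic velocity, rare anomalies.

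## 1 Introduction

This paper proves the Einstein relation for a particle with inertia in a random medium. To fix ideas, let $(x_i)$ be a Poisson process on $\mathbb R^d$ of any intensity, take $u_0\in C_c^\infty(\mathbb R^d)$, and set $U(x)=\sum_i u_0(x-x_i)$. A particle in this potential, in contact with a heat bath and pulled by a constant force $f$, obeys Langevin's equation
$$dX_t=V_t\,dt,\qquad dV_t=\big(f-\nabla U(X_t)-V_t\big)\,dt+\sqrt2\,dB_t. \tag{1}$$
Here $B$ is a standard Brownian motion, and units are chosen so that mass, friction and temperature equal one.

When $f=0$, the particle should diffuse with some diffusivity $D$. Einstein's prediction is that a small force produces the velocity $Df$, to first order. However, the dynamics is not reversible, the noise acts only on $V$, and $U$ is unbounded. It is not clear at the outset that a velocity exists.

**Theorem 1.** *In the Poisson potential above, for every $f\neq0$, $X_t/t$ converges almost surely to a deterministic vector $\bar v(f)\ne0$. Moreover, $\bar v(f)=Df+o(|f|)$ as $f\to0$.*

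*Remark.* Time goes to infinity first, at a fixed force. The particle therefore meets arbitrarily atypical parts of the medium, and one must show that it does not linger there.

For (1), the Einstein relation was proved for periodic potentials by Rodenhausen [13]. For random potentials, Papanicolaou and Varadhan [11] proved a central limit theorem at $f=0$. Lebowitz and Rost [7] proved a weak form of the relation, in which the force vanishes with the time horizon.

With the limits in the order of Theorem 1, Gantert, Mathieu and Piatnitski [4] proved the relation for reversible, uniformly elliptic diffusions with bounded coefficients of finite range. They built on Shen's law of large numbers [14]. Mathieu and Piatnitski [10] studied the corresponding steady states, and Bou-Rabee and Xu [1] recently obtained an algebraic rate of convergence. These results concern particles without inertia in bounded potentials. To our knowledge, neither the law of large numbers nor this form of the Einstein relation was known for (1) in a random potential, even a bounded one.

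Theorem 1 is a special case of Theorem 2, stated in Subsection 1.1. Subsection 1.2 states the estimate behind it, and Subsection 1.3 describes the proof. Section 2 collects preliminaries. Section 3 shows that the particle leaves any region where the potential is moderate, and Section 4 bounds the time spent at anomalies. Section 5 proves the law of large numbers, and Section 6 proves the Einstein relation. Section 7 lists some questions.

### 1.1 Model and main result statement

Let $\Omega=C^\infty(\mathbb R^d)$, with locally uniform convergence of all derivatives. Write $\theta_xU=U(x+\cdot)$ and
$$\Lambda_R(x)=\sup_{|y-x|\le R}\big(|U|+|\nabla U|+|\nabla^2U|\big)(y).$$
Let $\mathbf P$ be a probability measure on $\Omega$ with the following properties.

1. $\mathbf P$ is invariant under every $\theta_x$.
2. For some $r_0$, the restrictions of $U$ to two closed sets at distance at least $r_0$ are independent.
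3. $\mathbf E\,e^{p\Lambda_1(0)}<\infty$ for every $p$.

The set $\Omega_0=\{U:\Lambda_R(0)=O(\log R)\}$ has full measure, and for $U\in\Omega_0$ equation (1) has a unique global solution $Z_t=(X_t,V_t)$. Its law when started at $z$ is the *quenched* law $P_z^U$. Under the *annealed* law $\mathbb P$, the potential has law $\mathbf P$, and $Z_0$ is independent of it and uniform on $B_1\times B_1$. Here $B_R$ is the ball of radius $R$ about the origin.

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^d$. Let $\mu$ be the probability measure proportional to $e^{-U(0)}\mathbf P(dU)\gamma(dv)$. Write $\mathbb E_{\rm eq}$ for expectation when $f=0$, $X_0=0$ and $(U,V_0)$ has law $\mu$.

**Theorem 2.** *Let $d\ge1$, and assume 1–3.*

*(a) There is a symmetric positive definite matrix $D$ such that $\mathbb E_{\rm eq}[(X_t\cdot\xi)^2]/2t\to\xi\cdot D\xi$ for all $\xi\in\mathbb R^d$.*

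*(b) For every $f\ne0$ there is a deterministic vector $\bar v(f)$, with $f\cdot\bar v(f)>0$, such that for $\mathbf P$-almost every $U$ and every $z$,*
$$\lim_{t\to\infty}X_t/t=\bar v(f)\qquad P_z^U\text{-almost surely}.$$

*(c) As $f\to0$, $\ \bar v(f)=Df+o(|f|)$.*

**Example.** In the Poisson potential, $\Lambda_1(0)$ is at most a constant times a Poisson variable, so Theorem 1 follows. A stationary Gaussian field with smooth, compactly supported covariance also satisfies 1–3, by Fernique's theorem.

### 1.2 A rare anomaly estimate

For $f\neq0$, put $\lambda=|f|$, $\ell=f/\lambda$ and $H_k=\{y:\ell\cdot y\ge-k\}$. For real $n>1$, call a state $(x,v)$ *$n$-blue* if
$$\Lambda_{n^2}(x)\le\tfrac1{60}\log n\qquad\text{and}\qquad |v|\le n^{1/20},$$
and *$n$-red* otherwise. Fix a large $n_0=n_0(d,r_0)$. Let $n_\lambda$ be the least $n\ge n_0$ such that $n^{-1/20}\le\lambda\le\frac1{20}\log n$. For $\lambda\le1$ we have $n_\lambda\le C\lambda^{-20}$.

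**Theorem 3.** *For every $q$ there is a constant $C_q$, independent of $f$, with the following properties.*

*(a) For $s\ge0$ and $n\ge n_\lambda$, $\ \mathbb P(Z_s\text{ is }n\text{-red})\le C_qn^{-q}$.*

*(b) Let $A\subset\Omega$ be an event determined by $U|_{H_k}$, where $k\geq0$. If $s\ge m\ge\max\{n_\lambda,4(k+r_0)^2\}$, then*
$$\mathbb P(\theta_{X_s}U\in A)\le C_q\big(m^{d+1}\mathbf P(A)^{1/2}+m^{-q}\big).$$

Thus an anomaly that is rare in the medium is also rare as seen from the particle, uniformly in time.

### 1.3 Main proof ideas

Slonim [15] studies walks on $\mathbb Z^d$ among common blue sites and rare red sites. He compares the expected time spent at a site when it is red with the time spent there when it is blue. The color cannot affect the walk before the site is reached. Its effect afterwards is bounded uniformly in the rest of the environment. An induction on the size of the anomaly then shows that red sites receive a small share of the time.

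We adopt the same goal. The color of a point is independent of the path until the particle comes near. After that, where Slonim uses a recoupling argument, we use an escape estimate that holds in every moderate potential. This estimate can fail only near a larger anomaly, so our induction runs from large anomalies to small ones.

Theorem 3 is then used twice. First, it gives a steady state that is absolutely continuous on half-spaces. This yields the law of large numbers, in the spirit of Rassoul-Agha [12]. Second, we take the anomaly to be an atypical spatial average at scale $\lambda^{-1/2}$. This shows that the steady state converges to $\mu$ as $f\to0$. To compute the first-order response, we write the velocity as $-L_0g$, where $L_0$ is the unforced generator and $g$ is local, plus a small divergence.

Several other tools are borrowed. Forward and backward martingales come from Lyons and Zheng [9]. Bounds of order $\lambda$ on steady-state averages of divergences have precedents in [8, 10]. The decomposition of the velocity follows Varadhan's nongradient method [16]. Test functions linear in $v$ are standard in hypocoercivity [2], and the truncation in Claim 8 is familiar from degenerate homogenization [17].

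## 2 Preliminaries

Constants $c,C$ may change from line to line. Let $\Pi$ denote integration in $v$ against $\gamma$, and let $\nabla^*F=v\cdot F-\operatorname{div}_vF$ be the adjoint of $\nabla_v$. The generator of (1) is
$$L_f=v\cdot\nabla_x+(f-\nabla U)\cdot\nabla_v-\nabla^*\nabla_v .$$
Put $W(x)=U(x)-f\cdot x$ and $\pi_f=e^{-W(x)}dx\,\gamma(dv)$. The adjoint $L_0^*$ of $L_0$ in $L^2(\pi_0)$ is obtained by conjugating $L_0$ with the flip $v\mapsto-v$.

For a vector field $j(x)$ and a function $\varphi(x,v)$, direct computation gives
$$L_f(e^Uv\cdot j)=e^U(\operatorname{div}j+f\cdot j)+\nabla^*G_j,\qquad G_j=e^U\big((v\cdot j)\nabla U+(v\cdot\nabla)j-j\big), \tag{2}$$
$$\Pi L_0(e^U\varphi)=e^U\operatorname{div}\Pi(v\varphi). \tag{3}$$

Variation of constants gives
$$V_t=e^{-t}V_0+\int_0^te^{-(t-s)}\big(f-\nabla U(X_s)\big)ds+O_t,\qquad O_t=\sqrt2\int_0^te^{-(t-s)}dB_s. \tag{4}$$
The coordinates of $O_t$ are Gaussian with variance less than one. For $n\ge1$, $\sup_{t\le n}|O_t|$ exceeds $a$ with probability at most $Cne^{-ca^2}$.

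Let $P_z^\circ$ be the law of the *free* process, for which $U=0$ and $f=0$. It is Gaussian. By Girsanov's theorem, $P_z^U$ and $P_z^\circ$ are equivalent on $[0,t]$, with density
$$\exp\Big(-\tfrac12\int_0^t\nabla W(X_s)\cdot(dV_s+V_s\,ds)-\tfrac14\int_0^t|\nabla W(X_s)|^2ds\Big). \tag{5}$$
In particular, the law of $Z_1$ is equivalent to Lebesgue measure.

Suppose that $Y\in[0,1]$ depends on the path on $[0,t]$, and vanishes unless the path stays where $|\nabla W|\le a$. The Cauchy–Schwarz inequality gives
$$E_z^UY\le e^{a^2t/4}(E_z^\circ Y)^{1/2},\qquad E_z^\circ Y\le e^{a^2t/4}(E_z^UY)^{1/2}. \tag{6}$$

**Lemma 1.** *Let $U\in\Omega_0$. Let $F(x,v)$ be a vector field that is polynomial in $v$, with continuous coefficients. For $\varphi,\psi\ge0$,*
$$\int\pi_f(dz)\,\varphi(z)\,E_z^U\Big[e^{\int_0^t(\nabla^*F-|F|^2)(Z_s)\,ds}\,\psi(Z_t)\Big]\le\|\varphi\|_{L^2(\pi_f)}\|\psi\|_{L^2(\pi_f)}.$$

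*Proof.* Let $\tilde Z_s=(X_{t-s},-V_{t-s})$. The free process started from $dx\,\gamma(dv)$ is invariant under $Z\mapsto\tilde Z$. Since $\int\nabla W\cdot V\,ds=W(X_t)-W(X_0)$, formula (5) shows that the path measure $\int\pi_f(dz)P_z^U$ is invariant as well.

By mollification and Fatou's lemma, we may assume that $F$ is $C^1$. Let
$$I=\sqrt2\int_0^tF\cdot dB=\int_0^tF(Z_s)\cdot\big(dV_s+(V_s+\nabla W(X_s))\,ds\big).$$
Let $\tilde I$ be the same functional of $\tilde Z$, with $F$ replaced by $-F(x,-v)$. Add the Riemann sums for $I$ and $\tilde I$. The terms containing $\nabla W$ cancel, and the $dV$ terms combine to $-\sum\Delta F\cdot\Delta V$, which tends to $-2\int\operatorname{div}_vF\,ds$. Hence
$$I+\tilde I=2\int_0^t\nabla^*F(Z_s)\,ds. \tag{7}$$

The exponential in the lemma is therefore the geometric mean of $\exp(I-\int|F|^2)$ and $\exp(\tilde I-\int|F|^2)$. The first has conditional mean at most one given $Z_0$. By reversal, the second has conditional mean at most one given $Z_t$. Apply the Cauchy–Schwarz inequality. ∎

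## 3 Leaving a blue region

Let $\mathcal C_n$ be the event that $|V_t|\le2n^{1/20}$ for all $t\le n$.

**Proposition 1.** *Let $U\in\Omega_0$ and $n\ge n_\lambda$, and let $z=(x,v)$ be $n$-blue.*

*(a) $P_z^U\big(\mathcal C_n,\ \ell\cdot(X_n-x)\ge\sqrt n\big)\ge1-\exp(-n^{1/20})$.*

*(b) For Borel sets $S\subset\mathbb R^d$, $\ P_z^U(\mathcal C_n,\ X_n\in S)\le n|S|^{1/2}$.*

*(c) On $\mathcal C_n$, for $t\le n$, we have $|X_t-x|\le n^2-1$ and $|V_t|\le e^{-t}|v|+\log n+|O_t|$.*

*Proof.* Take $x=0$, $N=n^{1/20}$ and $b=\log N$, so that $N^{-1}\le\lambda\le b$. All inequalities below hold once $n_0$ is large. Part (c) follows from (4).

Multiply $U$ by a cutoff that equals one on $B_{n^2-1}$, vanishes off $B_{n^2}$, and has gradient at most $2$. By (c), this changes neither $\mathcal C_n$ nor the path on that event. We may thus assume that $|U|,|\nabla U|\le b$ everywhere. Then (4) gives
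$$P_z^U(\mathcal C_n^c)\le Cne^{-cN^2}\le\tfrac12e^{-N}.$$

For (b), apply (6) on the last $b^{-2}$ units of time. Over such an interval the free position has density at most $Cb^{3d}$, whatever the starting state. Hence $P_z^U(X_n\in S)\le Cb^{3d/2}|S|^{1/2}$.

For (a), we first smooth the starting state. Under $P_z^\circ$, each coordinate of $V_1$ has variance less than one. So for a large absolute constant $\sigma$, the law of $Z_1$ is at most $Ce^{C|v|^2}\nu$, where $\nu=\mathcal N(0,\sigma^2\mathrm{Id})\otimes\gamma$. With $t=n-1$, (6) gives
$$P_z^U(\ell\cdot X_n\le\sqrt n)\le e^{CN^2}P_\nu^U(\ell\cdot X_t\le\sqrt n)^{1/2}. \tag{8}$$

Let $g=e^Uv\cdot\ell$, and let $I=\sqrt2\int_0^te^{U(X_s)}\ell\cdot dB_s$. Let $\mathcal E$ be the event that
$$|X_0|\le t,\qquad\int_0^t(1+|V_s|^2)\,ds\le Nt,\qquad |g(Z_0)|,\ |g(Z_t)|,\ |I|\le\tfrac16N^{-2}t .$$
Under $P_\nu^U$, the velocity is within $2b$ of a stationary Ornstein–Uhlenbeck process $\bar O$. Its covariance operator has norm at most $2$, so $E\exp(\frac18\int_0^t|\bar O_s|^2ds)\le e^{dt/4}$. Also, $I$ has quadratic variation at most $2N^2t$. Since $t=N^{20}-1$, these facts and Gaussian tail bounds give $P_\nu^U(\mathcal E^c)\le e^{-N^{13}}$.

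By (2), $L_fg=\lambda e^U+\nabla^*G_\ell$, and $\lambda e^U\ge N^{-2}$. On $\mathcal E$, Itô's formula and the bound $|G_\ell|\le N(b|v|+1)$ give
$$\int_0^t\nabla^*G_\ell\,ds\le-\tfrac12N^{-2}t,\qquad\int_0^t|G_\ell|^2ds\le N^4t .$$
With $F=-\frac14N^{-6}G_\ell$, the exponent in Lemma 1 is thus at least $N^{-8}t/16$ on $\mathcal E$.

Apply that lemma with $\varphi=d\nu/d\pi_f$, and with $\psi$ the indicator of $\{|x|\le Nt,\ \ell\cdot x\le N^{10}\}$. We have $\|\varphi\|\le e^N$ and $\|\psi\|^2\le CN(Nt)^de^{bN^{10}}\le e^{N^{11}}$. On $\mathcal E$ we have $|X_t|\le Nt$. Therefore
$$P_\nu^U(\mathcal E,\ \ell\cdot X_t\le\sqrt n)\le\exp\big(N+\tfrac12N^{11}-\tfrac1{16}N^{-8}t\big)\le e^{-N^{11}}.$$
The right side of (8) is then less than $\frac12e^{-N}$, which proves (a). ∎

## 4 Rare anomaly theorem

*Proof of Theorem 3.* Fix $T<\infty$, and put
$$p(n)=\sup_{s\le T}\mathbb P(Z_s\text{ is }n\text{-red}),\qquad M_u=\max_{r\le u}\ell\cdot X_r .$$
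Let $n_\lambda\le m\le s\le T$. Let $J$ consist of $s$ and those of $m,m+1,\dots$ that do not exceed $s$. Let $\mathcal G_{s,m}$ be the event that, for every $j\in J$, the state $Z_{s-j}$ is $j$-blue and the path on $[s-j,s]$ satisfies the event in Proposition 1(a) with $n=j$. By the Markov property,
$$\mathbb P(\mathcal G_{s,m}^c)\le\sum_{j\in J}\big(p(j)+e^{-j^{1/20}}\big). \tag{9}$$

**Claim 1.** *On $\mathcal G_{s,m}$, we have $M_{s-m}\le\ell\cdot X_s-\frac12\sqrt m$ and $M_s\le\ell\cdot X_s+2m^2$.*

The intervals $[s-j,s-j+1]$, $j\in J$, cover $[0,s-m]$. For $r$ in such an interval,
$$\ell\cdot(X_s-X_r)\ge\sqrt j-2j^{1/20}\ge\tfrac12\sqrt m.$$
This gives the first bound. The second follows from it and Proposition 1(c).

**Claim 2.** *If $A$ is determined by $U|_{H_k}$ and $k+r_0\le\frac12\sqrt m$, then*
$$\mathbb P(\mathcal G_{s,m},\ \theta_{X_s}U\in A)\le Cm^{d+1}\mathbf P(A)^{1/2}.$$

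Put $u=s-m$. On the event in question, $X_s$ lies in
$$S=\{y:\ |y-X_u|\le m^2,\ \ M_u\le\ell\cdot y-k-r_0,\ \ \theta_yU\in A\}.$$
Fix $y$. The event that the first two conditions hold is determined by $Z_0$, the noise, and $U$ on $\{y':\ell\cdot y'\le\ell\cdot y-k-r_0\}$. The third condition is determined by $U$ on $y+H_k$. By assumption 2 these events are independent. Integrating over $y$ gives $\mathbb E|S|\le Cm^{2d}\mathbf P(A)$.

Given $U$ and the path up to time $u$, the set $S$ is fixed. Proposition 1(b) thus bounds the probability by $m\,\mathbb E|S|^{1/2}$. Jensen's inequality proves the claim.

**Claim 3.** *For $q\ge2$ and $n\ge n_\lambda$, $\ p(n)\le C_qn^{-q}$, where $C_q$ does not depend on $T$ or $f$.*

Let $m=n^5$. By assumption 3 and a union bound,
$$\mathbf P\big(\Lambda_{2m^2}(0)>\tfrac1{60}\log n\big)\le C_{q'}n^{-q'}\qquad\text{for every }q'. \tag{10}$$

Suppose first that $s<m$. Outside the event in (10), $Z_0$ is $m$-blue. Proposition 1(a),(c) then shows that $Z_s$ is $n$-red with probability at most $C_qn^{-q}$.

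Now let $s\ge m$. Apply Claim 2 with $k=n^2$ and $A=\{\Lambda_{n^2}(0)>\frac1{60}\log n\}$, using (10). On $\mathcal G_{s,m}$, Proposition 1(c) bounds $|V_s|$ by $1+\log m$ plus the norm of a Gaussian vector with coordinate variances less than one. With (9), we obtain
$$\mathbb P(Z_s\text{ is }n\text{-red})\le C_qn^{-q}+\sum_{j\in J}p(j).$$

Let $\Gamma=\sup_{n\ge n_\lambda}n^qp(n)$. This is finite, because only the first case occurs when $n^5>T$. The last sum is at most $3\Gamma m^{1-q}\le\frac12\Gamma n^{-q}$. Hence $\Gamma\le C_q+\frac12\Gamma$, which proves the claim.

Since $T$ is arbitrary, Claim 3 gives (a). It also turns (9) into
$$\mathbb P(\mathcal G_{s,m}^c)\le C_qm^{-q}. \tag{11}$$
Together with Claim 2, this gives (b). ∎

## 5 The steady state and the limiting velocity

Call a function $a:\Omega\to\mathbb R$ *moderate* if it is continuous and, for some $R$ and $C$, it depends only on $U|_{B_R}$ and satisfies $|a|\le Ce^{C\Lambda_R(0)}$. We identify $a$ with the field $x\mapsto a(\theta_xU)$.

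Let $\mathcal T_i$ be the class of polynomials in $v$ whose coefficients, together with their $x$-derivatives up to order $i$, are moderate. We use the same notation for vector fields. For example, $e^U\in\mathcal T_2$ and $\nabla U\in\mathcal T_1$.

**Proposition 2.** *For each $f\ne0$, the process $(\theta_{X_t}U,V_t)$ has an invariant probability measure $Q=Q_f$ on $\Omega_0\times\mathbb R^d$ with the following properties.*

*(a) The bounds of Theorem 3 hold with $Q$ in place of the law of $(\theta_{X_s}U,V_s)$. In particular, $Q\ll\mathbf P$ on the $\sigma$-field generated by $U|_{H_k}$, for every $k$.*

*(b) $Q(L_fg)=0$ for all $g\in\mathcal T_1$.*

*(c) $f\cdot Q(v)>0$, and for all $F\in\mathcal T_0$,*
$$Q(\nabla^*F)^2\le2\,f\cdot Q(v)\;Q(|F|^2)\le4\lambda^2\,Q(|F|^2).$$

*Proof.* Average the annealed law of $(\theta_{X_s}U,V_s)$ over $s\in[0,t]$, for $t=1,2,\dots$. By Theorem 3, the velocities and the restrictions of the potential to each ball are tight. Let $Q$ be a subsequential weak limit.

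The bounds of Theorem 3 pass to $Q$ for open events. Bound (b) of that theorem then extends to all events determined by $U|_{H_k}$, by outer regularity. Letting $m\to\infty$ gives absolute continuity. The Borel–Cantelli lemma shows that $Q$ is carried by $\Omega_0\times\mathbb R^d$. On that set, solutions of (1) depend continuously on the potential and the initial state, so $Q$ is invariant.

Theorem 3(a) bounds all moments of $|V_s|$ and $e^{\Lambda_R(X_s)}$, uniformly in $s$. The averages of every function in $\mathcal T_0$ therefore converge along the subsequence to its $Q$-mean. Itô's formula now gives (b).

For (c), apply Lemma 1, taking $\varphi\pi_f$ to be the law of $Z_0$ and
$$\psi(x,v)=e^{W(x)/2}(1+|x|)^{-d}.$$
Then $\|\psi\|$ is a finite constant, and $\log\|\varphi\|\le C+\lambda+\Lambda_1(0)$. By Jensen's inequality,
$$\mathbb E\int_0^t(\nabla^*F-|F|^2)\,ds\le\tfrac12f\cdot\mathbb EX_t+O(\log t).$$
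Dividing by $t$ gives $Q(\nabla^*F-|F|^2)\le\frac12f\cdot Q(v)$. Replacing $F$ by its real multiples gives $f\cdot Q(v)\ge0$ and the first inequality in (c). The constant field $F=Q(v)$ then gives $|Q(v)|\le2\lambda$, and hence the second.

Finally, (b) and (2) give
$$\lambda\,Q(e^U)=-Q(\nabla^*G_\ell)\le\big(2\,f\cdot Q(v)\;Q(|G_\ell|^2)\big)^{1/2}, \tag{12}$$
so $f\cdot Q(v)>0$. ∎

*Proof of Theorem 2(b).* Start the process with $X_0=0$ and $(U,V_0)$ distributed as $Q$. By Birkhoff's theorem, $X_t/t$ converges almost surely to a random vector $Y$ with mean $Q(v)$.

Fix $\bar v$ in the support of the law of $Y$, and fix $\varepsilon>0$. Let $E$ be the event that $\lim X_t/t$ exists and lies within $\varepsilon$ of $\bar v$. For $k>0$, put
$$h(U,z)=P_z^U\big(E,\ \ell\cdot X_t>-k\text{ for all }t\ge0\big).$$
This depends on $U$ only through $U|_{H_k}$.

**Claim 4.** *There are $k,\delta>0$ and a bounded set $K\subset\mathbb R^{2d}$ such that $\mathbf P\big(\int_Kh(U,z)\,dz>\delta\big)>\delta$.*

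Under $Q$, the initial state is almost surely $n$-blue for all large integers $n$. Proposition 1(a) and the Borel–Cantelli lemma give $\ell\cdot X_t\to\infty$. So for large $k$, the event defining $h$ has positive probability for the stationary process. Since $Z_1$ has a density, the Markov property shows that $\int h(U,z)\,dz>0$ with positive $Q$-probability. By Proposition 2(a), this also has positive $\mathbf P$-probability. The claim follows.

**Claim 5.** *$\mathbb P(E)=1$.*

Fix $\eta>0$. We find $c>0$ such that, for all large $s$ and every event $\mathcal B$ determined by the path on $[0,s]$,
$$\mathbb P(\mathcal B)\ge\eta\quad\Longrightarrow\quad\mathbb P(\mathcal B\cap E)\ge c. \tag{13}$$
This suffices. If $\mathbb P(E^c)=2\eta$, approximating $E^c$ by such events $\mathcal B$ contradicts (13).

By Claim 1, (11) and Theorem 3(a), we can choose $m$ so that, for every $s\ge m$, the event
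$$\mathcal B'=\{|V_s|\le m,\ M_s\le\ell\cdot X_s+2m^2\}$$
has probability at least $1-\eta/2$. Let $y$ be a point of $\mathbb Z^d$ nearest to $X_s+(2m^2+k+r_0+d)\ell$, with a fixed rule for ties. On $\mathcal B'$, the path up to time $s$ stays at distance at least $r_0$ from $y+H_k$. Decompose according to the value of $y$, and use independence as in Claim 2. We get
$$\mathbb P\Big(\mathcal B\cap\mathcal B',\ \int_Kh(\theta_yU,z)\,dz>\delta\Big)\ge\delta\eta/2. \tag{14}$$

On $\mathcal B'$, consider the free process started at $Z_s$ and killed when its position leaves $X_s+B_R$. For large $R$, its density at time one is bounded below on $(y,0)+K$ by a positive constant. Indeed, its bridges are Gaussian, with bounded means relative to $X_s$ and a fixed covariance.

By Theorem 3(a), there is $C'$ such that $\mathbb P(\Lambda_R(X_s)>C')\le\delta\eta/4$ for all $s$. Remove this event from the one in (14). On what remains, the second inequality in (6) and the Markov property give $P_{Z_s}^U(E)\ge c'$, where $c'>0$ does not depend on $s$ or $\mathcal B$. This proves (13) and the claim.

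Since $\varepsilon$ is arbitrary, $X_t/t\to\bar v$ $\mathbb P$-almost surely. This holds for every $\bar v$ in the support of $Y$, so $Y$ is constant and
$$\bar v(f)=Q_f(v). \tag{15}$$
The law of $Z_1$ is equivalent to Lebesgue measure from every starting state, so the convergence extends to every $z$. Proposition 2(c) gives $f\cdot\bar v(f)>0$. ∎

## 6 The Einstein relation

If $h\in\mathcal T_i$ and $\Pi h=0$, expanding in Hermite polynomials shows that
$$\mathcal Fh:=\nabla_v(\nabla^*\nabla_v)^{-1}h$$
belongs to $\mathcal T_i$ and satisfies $\nabla^*\mathcal Fh=h$.

### 6.1 Convergence of the steady state

**Lemma 2.** *For all $p,\varepsilon>0$ and $\lambda\le1$, $\ Q_f\big(e^{p\Lambda_{1/\lambda}(0)}+|v|^p\big)\le C_{p,\varepsilon}\lambda^{-\varepsilon}$.*

*Proof.* Let $t\ge\lambda^{-\varepsilon}$ and $A=\{\Lambda_{1/\lambda}(0)>\log t\}$. By assumption 3, $\mathbf P(A)\le C_qt^{-q}$ for every $q$. Apply Proposition 2(a) with $k=1/\lambda$ and $m=Ct^{20/\varepsilon}$. This gives $Q_f(A)\le C_{q,\varepsilon}t^{-q}$ for every $q$. Integrating in $t$ and renaming $\varepsilon$ bounds the first term.

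For $p\ge1$, (4) and stationarity give $Q_f(|v|^p)\le C_p\big(1+Q_f(|\nabla U|^p)\big)$. This bounds the second term. ∎

**Proposition 3.** *For every $h\in\mathcal T_1$, $\ Q_f(h)\to\mu(h)$ as $f\to0$.*

*Proof.* By Proposition 2(c) and Lemma 2, $Q_f(h-\Pi h)=O(\lambda^{1-\varepsilon})$. We may therefore assume that $h$ does not depend on $v$, and that $\mu(h)=0$. Then $a=e^{-U}h$ has $\mathbf P$-mean zero.

Put $R=\lambda^{-1/2}$, and define
$$a_R(U)=\frac1{|B_R|}\int_{B_R}a(\theta_yU)\,dy,\qquad j(U)=-\frac1{|B_R|}\int_{B_R}\int_0^1y\,a(\theta_{ry}U)\,dr\,dy .$$
Then $\operatorname{div}j=a-a_R$. For small $\lambda$, both $j$ and $\nabla j$ are bounded by $CRe^{C\Lambda_{1/\lambda}(0)}$. By (2), Proposition 2(b),(c) and Lemma 2,
$$Q_f(h)-Q_f(e^Ua_R)=-Q_f(e^Uf\cdot j)-Q_f(\nabla^*G_j)=O(R\lambda^{1-\varepsilon})\to0 .$$

It remains to treat $a_R$. The field $a$ is centered, has finite range, and has all moments. Hence $\mathbf E|a_R|^p\le C_pR^{-dp/2}$ for $p\ge2$. The anomaly $A=\{|a_R|>R^{-1/4}\}$ thus has $\mathbf P(A)=O(\lambda^q)$ for every $q$.

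Proposition 2(a), with $k=1/\lambda$ and $m=C\lambda^{-20}$, gives the same bound for $Q_f(A)$. By Lemma 2,
$$Q_f(e^U|a_R|)\le R^{-1/4}Q_f(e^U)+Q_f(e^{2U}a_R^2)^{1/2}Q_f(A)^{1/2}\to0 .\qquad∎$$

### 6.2 A decomposition of the velocity

We use three classical facts.

* **Hypoellipticity** [5]. Every distributional solution of $L_0^*u=0$ is smooth.
* **The de Rham theorem and Nečas' inequality** [3, Chapter III]. A vector-valued distribution $\Psi$ on $\mathbb R^d$ that annihilates divergence-free test fields equals $\nabla\psi$ for some distribution $\psi$. If $1<p<\infty$ and $\Psi\in W^{-1,p}(B_1)$, then $\inf_c\|\psi-c\|_{L^p(B_1)}\le C\|\Psi\|_{W^{-1,p}(B_1)}$.
* **The spatial ergodic theorem** [6, Chapter 7]. If $a\in L^p(\mathbf P)$ with $1\le p<\infty$, then almost surely $x\mapsto a(\theta_{Rx}U)$ converges weakly to $\mathbf Ea$ in $L^p(B_1)$ as $R\to\infty$.

**Proposition 4.** *For every $\xi\in\mathbb R^d$ and $\varepsilon>0$, there are $g\in\mathcal T_2$ and $F\in\mathcal T_1$ such that*
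$$v\cdot\xi=-L_0g+\nabla^*F,\qquad\mu(|F|^2)\le\varepsilon^2 .$$

*Proof.* Let $\mathcal A=\{g\in\mathcal T_2:\Pi L_0g=0\}$. Let $\mathcal H$ be the space of $w\in L^2(\mu)$ with $\Pi w=0$ and $\nabla_vw\in L^2(\mu)$. By the Gaussian Poincaré inequality, $\{\nabla_vw:w\in\mathcal H\}$ is closed in $L^2(\mu)$.

It suffices to show that $\{\mathcal FL_0g:g\in\mathcal A\}$ is dense in this space, since we can then take $F=\mathcal F(v\cdot\xi+L_0g)$. So suppose that $w\in\mathcal H$ and
$$\mu(w\,L_0g)=0\qquad\text{for all }g\in\mathcal A. \tag{16}$$
We must show that $w=0$.

Write $w(x,v)=w(\theta_xU,v)$, and put
$$T=\Pi(w\,v\otimes v),\qquad a=T\nabla U-\Pi(vw).$$
Hölder's inequality and assumption 3 show that $a,T\in L^{3/2}(\mathbf P)$. By (3), $e^Uv\cdot\xi\in\mathcal A$ for every $\xi$. Inserting these functions in (16) gives $\mathbf Ea=0$.

**Claim 6.** *For almost every $U$, there is $\psi(x)$ with $\nabla\psi=a-\operatorname{div}T$, and $u=w+\psi$ is a smooth solution of $L_0^*u=0$.*

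Let $\varphi(x,v)$ be a deterministic polynomial in $v$, with coefficients in $C_c^\infty$, such that $\operatorname{div}\Pi(v\varphi)=0$. Let $\zeta$ be a bounded, continuous, local function on $\Omega$. By (3), the function
$$g(U,v)=e^{U(0)}\int\zeta(\theta_{-y}U)\,\varphi(y,v)\,dy$$
belongs to $\mathcal A$. By stationarity, (16) becomes $\mathbf E[\zeta\int wL_0(e^U\varphi)\,d\pi_0]=0$. Since $\zeta$ is arbitrary, almost surely
$$\int w\,L_0(e^U\varphi)\,d\pi_0=0 . \tag{17}$$
The integral is continuous in $\varphi$ for the local $L^2(\pi_0)$ norms of $\varphi$, $\nabla_x\varphi$ and $\nabla_v\varphi$. By separability, (17) holds almost surely for all such $\varphi$ at once.

For any vector field $j\in C_c^\infty$, (2) gives
$$\int w\,L_0(e^Uv\cdot j)\,d\pi_0=\int(a\cdot j+T:\nabla j)\,dx .$$
By (17), this vanishes when $\operatorname{div}j=0$. Hence $a-\operatorname{div}T=\nabla\psi$, with $\psi\in L^{3/2}_{\rm loc}$.

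Now drop the constraint on $\varphi$, and put $j=\Pi(v\varphi)$. Applying (17) to $\varphi-v\cdot j$, and then using (3), we get
$$\int wL_0(e^U\varphi)\,d\pi_0=-\int\psi\operatorname{div}j\,dx=-\int\psi L_0(e^U\varphi)\,d\pi_0 .$$
Truncating Hermite expansions extends this identity to $\varphi\in C_c^\infty(\mathbb R^{2d})$. Hypoellipticity completes the proof of the claim.

**Claim 7.** *Almost surely, there are constants $c_R$ such that, for every $\delta>0$,*
$$\pi_0\big(|x|\le R,\ |u-c_R|>\delta R\big)=o(R^d).$$

The function $\psi(Rx)/R$ has gradient $a(R\,\cdot)-R^{-1}\operatorname{div}[T(R\,\cdot)]$. By the ergodic theorem, $a(R\,\cdot)\to0$ weakly in $L^{3/2}(B_1)$, and hence strongly in $W^{-1,3/2}(B_1)$. Also, $R^{-1}T(R\,\cdot)\to0$ in $L^{3/2}(B_1)$. By Nečas' inequality, there are $c_R$ such that $\{x\in B_R:|\psi-c_R|>\delta R/2\}$ has volume $o(R^d)$.

We next use a consequence of truncation and the ergodic theorem: the integral of an integrable stationary field over subsets of $B_R$ of measure $o(R^d)$ is $o(R^d)$. Applied to $e^{-U}$, this converts volume into $\pi_0$-measure. Finally, $\int_{|x|\le R}w^2\,d\pi_0=O(R^d)$, so Chebyshev's inequality handles $w$. This proves the claim.

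**Claim 8.** *$w=0$.*

Replace $u$ by $u-c_R$. Choose a smooth convex $\beta$ with $\beta(0)=0$, $|\beta'|\le2\delta R$, and $\beta''=1$ on $[-\delta R,\delta R]$. Then
$$L_0^*\beta(u)=\beta''(u)|\nabla_vw|^2.$$
Let $\chi(x)\in[0,1]$ equal one on $B_{R/2}$, vanish off $B_R$, and satisfy $|\nabla\chi|\le C/R$. Integrating by parts twice gives
$$\int\chi\,\beta''(u)|\nabla_vw|^2d\pi_0=\int\beta(u)\,v\cdot\nabla\chi\,d\pi_0=\int\beta'(u)\,\nabla_vw\cdot\nabla\chi\,d\pi_0\le C\delta\int_{|x|\le R}|\nabla_vw|\,d\pi_0 .$$
To justify the first equality, insert a cutoff $\chi_1(v/K)$ and let $K\to\infty$. The extra terms are bounded by a constant times $|\beta(u)|\mathbf 1_{\{|x|\le R,\,|v|\ge K\}}$. They vanish in the limit, because $(1+|v|)\beta(u)$ is $\pi_0$-integrable on $\{|x|\le R\}$.

Divide by $R^d$ and let $R\to\infty$. By Claim 7 and the same truncation argument, the set where $|u|>\delta R$ can be neglected on the left. The ergodic theorem gives $\mu(|\nabla_vw|^2)\le C\delta\,\mu(|\nabla_vw|)$. Letting $\delta\to0$ proves the claim and the proposition. ∎

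### 6.3 Mobility equals diffusivity

*Proof of Theorem 2(a) and (c).* Fix $\xi$ and $\varepsilon$, and take $g,F$ from Proposition 4. By (15) and Proposition 2(b),
$$\bar v(f)\cdot\xi=f\cdot Q_f(\nabla_vg)+Q_f(\nabla^*F).$$
Propositions 2(c) and 3 now give
$$\limsup_{f\to0}\frac{|\bar v(f)\cdot\xi-f\cdot\mu(\nabla_vg)|}{|f|}\le2\varepsilon .$$
Comparing two values of $\varepsilon$ shows that $\mu(\nabla_vg)$ converges as $\varepsilon\to0$. Call the limit $\Theta\xi$. Then
$$\bar v(f)\cdot\xi=f\cdot\Theta\xi+o(|f|), \tag{18}$$
so $\Theta$ is linear. It remains to identify $\Theta$.

Below, norms are those of $L^2(\mu)$. By stationarity of $\mathbf P$, the operators $L_0$ and $L_0^*$ are adjoint under $\mu$. Multiplying the decomposition by $g$ gives
$$\|\nabla_vg\|^2=\xi\cdot\mu(\nabla_vg)-\mu(F\cdot\nabla_vg).$$
Thus $\|\nabla_vg\|\le|\xi|+\varepsilon$, and $\|\nabla_vg\|^2\to\xi\cdot\Theta\xi$ as $\varepsilon\to0$.

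Under $\mathbb E_{\rm eq}$, the process $(\theta_{X_t}U,V_t)$ is stationary, and its law is unchanged by reversing time and velocity. This follows from the invariance in the proof of Lemma 1, by summing over unit cubes and using stationarity of $\mathbf P$. Hence (7) gives
$$\mathbb E_{\rm eq}\Big(\int_0^t\nabla^*F\,ds\Big)^2\le2t\varepsilon^2 .$$
By Itô's formula,
$$X_t\cdot\xi=g(Z_0)-g(Z_t)+\sqrt2\int_0^t\nabla_vg\cdot dB+\int_0^t\nabla^*F\,ds .$$
So $\big(\mathbb E_{\rm eq}(X_t\cdot\xi)^2/2t\big)^{1/2}$ lies within $\varepsilon+o(1)$ of $\|\nabla_vg\|$. Letting $t\to\infty$ and then $\varepsilon\to0$ shows that
$$\mathbb E_{\rm eq}(X_t\cdot\xi)^2/2t\to\xi\cdot\Theta\xi .$$

To see that $\Theta$ is symmetric, let $g'$ correspond to another vector $\xi'$, and put $\hat g'(U,v)=g'(U,-v)$. Compute $-\mu(\hat g'L_0g)$ in two ways. The decomposition for $g$ gives $-\xi\cdot\mu(\nabla_vg')+O(\varepsilon)$. Moving $L_0$ onto $\hat g'$ and using the decomposition for $g'$ gives $-\xi'\cdot\mu(\nabla_vg)+O(\varepsilon)$. Hence $\xi\cdot\Theta\xi'=\xi'\cdot\Theta\xi$.

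Set $D=\Theta$. Then (18) is part (c). Finally, fix a unit vector $\ell$, divide (12) by $\lambda$, and let $\lambda\to0$. Proposition 3 gives
$$\mu(e^U)^2\le2\,(\ell\cdot D\ell)\,\mu(|G_\ell|^2).$$
So $D$ is positive definite, which completes the proof of (a). ∎

## 7 Concluding Remarks and Further Questions

The proof of Proposition 3 is quantitative, but that of Proposition 4 is not. We therefore obtain no rate in Theorem 2(c). For bounded potentials without inertia, an algebraic rate is known [1].

**Question 1.** Under assumptions 1–3, is $|\bar v(f)-Df|=O(|f|^{1+\alpha})$ for some $\alpha>0$?

Assumption 3 makes anomalies of size $\log n$ rarer than every power of $n$. Yet $\mu$ is defined as soon as $\mathbf Ee^{-U(0)}<\infty$.

**Question 2.** Which exponential moments of the wells and of the barriers are necessary for Theorem 2, and how does the answer depend on $d$?

Theorem 3 does not by itself control fluctuations about the limiting velocity.

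**Question 3.** Does $(X_t-t\bar v(f))/\sqrt t$ satisfy a central limit theorem whose covariance tends to $2D$ as $f\to0$?
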